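\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\va}{\varepsilon}
\newcommand{\pa}{\mathbf{a}}
\newcommand{\x}{\mathbf{x}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}

\title{Kolmogorov Diffeomorphisms That Are Not Bernoulli\\ in Dimension Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\subsection*{Abstract}
We prove that every closed connected manifold of dimension at least three carries a $C^\infty$ volume preserving diffeomorphism that is Kolmogorov but not Bernoulli. On surfaces the two properties are equivalent, by a theorem of Pesin. The lowest dimension in which they were known to differ was four, by a theorem of Kanigowski, Rodriguez Hertz and Vinhage. The Kolmogorov property comes from a minimal foliation tangent to the stable and unstable directions. The Bernoulli property is destroyed by an iterative scheme of perturbations, each of which delays the orbits on a thin window of leaves.

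\section{Introduction}

A diffeomorphism that preserves a smooth probability measure is \emph{Bernoulli} if it is measurably isomorphic to a Bernoulli shift. It is \emph{Kolmogorov} if all its non-trivial factors have positive entropy. The first property implies the second. The converse fails for abstract transformations, as shown by Ornstein \cite{O73} and, with a very natural example, by Kalikow \cite{Kal}. It does hold for many classical smooth systems, such as toral automorphisms \cite{Kz} and geodesic flows on hyperbolic surfaces \cite{OW}.

Pesin \cite{P77} proved that the converse holds whenever no Lyapunov exponent vanishes. In particular, it holds for all smooth area preserving diffeomorphisms of surfaces. This paper is concerned with the next dimension.

\begin{question}
Is every smooth volume preserving Kolmogorov diffeomorphism of a closed three-dimensional manifold Bernoulli?
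\end{question}

The first smooth Kolmogorov maps that are not Bernoulli were built by Katok \cite{K80} in dimension eight. Rudolph \cite{R88} gave examples in dimension five. Kanigowski, Rodriguez Hertz and Vinhage \cite{KRV} reached dimension four, leaving dimension three as the only undecided case. As far as we know, it has remained open since.

All these examples are skew products over a hyperbolic base, and that method stops at dimension four. Indeed, a skew product with circle fibers that preserves the product volume is an isometric extension, and weakly mixing isometric extensions of Bernoulli shifts are Bernoulli \cite{R78}. The answer is also known to be positive for certain partially hyperbolic diffeomorphisms of $\T^3$ \cite{PTV}, and for exponentially mixing diffeomorphisms in any dimension \cite{DKR}.

We show that in general the answer is negative.

\begin{theorem}\label{main}
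There is a $C^\infty$ volume preserving diffeomorphism of $\T^3$ that is Kolmogorov and not Bernoulli.
\end{theorem}

The topology of the manifold imposes no restriction.

\begin{theorem}\label{all}
Every closed connected Riemannian manifold of dimension at least three carries a $C^\infty$ volume preserving diffeomorphism that is Kolmogorov and not Bernoulli.
\end{theorem}

Together with Pesin's theorem, this gives the complete picture.

\begin{corollary}
The Kolmogorov and Bernoulli properties are equivalent for the $C^\infty$ volume preserving diffeomorphisms of a closed connected manifold $M$ if and only if $\dim M\leq2$.
\end{corollary}

The map of Theorem \ref{main} necessarily has one positive, one zero and one negative Lyapunov exponent. It is not partially hyperbolic. Flat functions are essential to the construction, so we obtain no information on the real analytic case.

\section{Background and Organization}

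\subsection{Ergodic Theory}

We write $\T=\R/\Z$, and for $z\in\T$ we denote by $|z|$ its distance from $0$. The Pinsker $\sigma$-algebra of a system is its largest factor of zero entropy. It is trivial exactly when the system is Kolmogorov.

\begin{theorem}[\cite{P77}, {\cite[Theorem B]{LY}}]\label{pinsker}
Let $f$ be a $C^2$ diffeomorphism of a closed manifold, preserving a probability measure. Every Pinsker-measurable function agrees almost everywhere with one that is constant on the sets $\{\x':\limsup_{n\to\infty}\frac1n\log d(f^n\x,f^n\x')<0\}$. The same holds for $f^{-1}$.
\end{theorem}

\begin{theorem}[Coud\`ene \cite{Cou}]\label{coudene}
Let $G$ be an invertible map of a metric space, preserving a Borel probability measure, and let $g$ be a weak accumulation point of $(g_0\circ G^n)_{n\geq0}$, with $g_0\in L^2$. Outside a null set, $g(\xi)=g(\xi')$ whenever $d(G^n\xi,G^n\xi')\to0$ as $n\to+\infty$ or as $n\to-\infty$.
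\end{theorem}

A joining of two systems is an invariant measure on their product with the given marginals. For stationary processes $\mathbf X,\mathbf X'$ on a finite alphabet, $\bar d(\mathbf X,\mathbf X')$ is the least probability of $\{X_0\neq X_0'\}$ over all joinings. We denote entropy by $\Ent$.

\begin{theorem}[Ornstein \cite{O74}]\label{ornstein}
The process $\mathbf X$ generated by any finite partition of a Bernoulli system is finitely determined. That is, if ergodic processes $\mathbf X_k$ converge weakly to $\mathbf X$ and $\Ent(\mathbf X_k)\to\Ent(\mathbf X)$, then $\bar d(\mathbf X_k,\mathbf X)\to0$.
\end{theorem}

\subsection{Pesin Blocks}

Let $L$ be a covering space of an open subset of $\T^2$, with the flat metric. Let $\mathcal B\subset\T^2$ be a finite union of horizontal and vertical circles that contains the complement of this open set. Let $F$ be a diffeomorphism of $L$ such that the first and second derivatives of $F^{\pm1}$ are bounded by $B$.

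Given $\lambda>0$ and $C\geq10$, set $e_j=Ce^{\lambda|j|/1000}$. The \emph{block} $\Lambda=\Lambda(\lambda,C)$ is the set of points $w$ whose orbit $w_j=F^jw$ carries an invariant splitting into lines $E^s\oplus E^u$ such that, for $j\in\Z$ and $n\geq0$,
\begin{gather*}
\|DF^n|_{E^s(w_j)}\|\leq e_je^{-\lambda n},\qquad \|DF^{-n}|_{E^u(w_j)}\|\leq e_je^{-\lambda n},\\
\angle(E^s(w_j),E^u(w_j))\geq1/e_j,\qquad \dist(w_j,\mathcal B)\geq1/e_j.
\end{gather*}
A point is \emph{regular} if it belongs to some block.

\begin{theorem}[Pesin \cite{P76}; see {\cite[Parts I and II]{KS}}, {\cite[Chapters 7 and 8]{BP}}]\label{pesin}
Every regular point $w$ has a stable manifold $W^s(w)$, which is an immersed curve tangent to $E^s(w)$. These curves are disjoint or equal, and $F$ permutes them. Their tangent vectors are exponentially contracted, and their holonomies between transversals are absolutely continuous. Moreover, on a block $\Lambda$ the following holds.
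\begin{enumerate}
\item There are $r,C'>0$ such that, for $w\in\Lambda$, the curve $W^s(w)$ contains an arc $W^s_r(w)$ of length $2r$ centered at $w$, and $\|DF^nv\|\leq C'e^{-\lambda n/2}\|v\|$ for all $v$ tangent to this arc and $n\geq0$.
\item For every $\va>0$ there is $s>0$ with the following property. In the ball of radius $s$ around $w\in\Lambda$, the arcs $W^s_r(a)$ of the points $a\in\Lambda$ of the ball have tangent lines $\va$-close to $E^s(w)$. Their holonomy between two curves in the ball, with tangent lines $s$-close to $E^u(w)$, has Jacobian $\va$-close to $1$.
\end{enumerate}
The numbers $r,C'$ depend only on $B,\lambda,C$, and $s$ depends in addition on $\va$. The symmetric statements hold for unstable manifolds.
\end{theorem}

The proofs of these statements take place in Lyapunov charts along the orbits of the block. This is why only the listed constants enter, and why $L$ need not be compact. We always take $r$ so small that the iterates $F^nW^s_r(w)$ and $F^{-n}W^u_r(w)$, $n\geq0$, are disjoint from $\mathcal B$.

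\subsection{Plan of Proof and Structure of the Paper}

The Kolmogorov property rests on the ergodicity mechanism that Argentieri and Ulliana (\cite{AU}, \cite[Chapter 2]{U}), following Rodriguez Hertz \cite{RH}, use for non-accessible perturbations of toral automorphisms. If the stable and unstable directions are jointly integrable, and the holonomy of the resulting foliation is a minimal action by translations, then saturated sets are trivial and the map is Kolmogorov. In their setting a Diophantine condition is needed to linearize the holonomy. We build in a linear holonomy from the start. Its rotation number $\alpha$ may then be Liouville, and the leaves may equidistribute as slowly as we wish.

Our iteration resembles the scheme of Avila and Ulliana \cite[Chapter 3]{U} for Schr\"odinger operators. It alternates a perturbation aimed at one short window with a stability statement, which dictates the scale of the next step. The windows are measured in a coordinate uniformized by a distribution function. Our windows are sets of leaves rather than of energies, and the function $\mathcal N$ of Section \ref{perturbations} plays the part of the integrated density of states.

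Each leaf of our maps is a chain of cells, labelled $y,y+\alpha,y+2\alpha,\dots$, which orbits traverse in this order. If $\alpha=p/q$, then $z=qy$ is a first integral. If we replace $\alpha$ by a Farey neighbour $\tilde p/\tilde q$, then $z$ starts to rotate slowly, like the hand of a clock, and $\tilde z=\tilde qy$ is the new first integral. We insert a delay in the cells with $|y|<1/2\tilde q$, so that the speed of the clock depends on $\tilde z$. Two orbits with different values of $|\tilde z|$ then have different values of $|z|$ most of the time. By induction, they disagree on the first integrals of all earlier stages. Thus typical ergodic components of the approximating maps stay $\bar d$-far from one another, and by Theorem \ref{ornstein} the limit is not Bernoulli.

The other ingredients also have precedents. The maps on the leaves are linked twist maps \cite{BE}. The delays are a smooth version of the spacers of \cite{O73}. They come from stopping points as in Kochergin's flows \cite{Koc}, which also appear in \cite{KRV}. The approximation by rational rotation numbers is in the spirit of \cite{AK}.

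Section \ref{geometry} defines the maps and proves their hyperbolicity along the leaves. Section \ref{kolmogorov} proves the Kolmogorov property. Section \ref{decorrelation} gives the independence estimate that makes the clock accurate. Section \ref{perturbations} contains the main perturbation, and Section \ref{scheme} iterates it to prove Theorem \ref{main}. Section \ref{manifolds} proves Theorem \ref{all}.

\section{Geometric Preliminaries}\label{geometry}

\subsection{A Family of Diffeomorphisms}

We use coordinates $\x=(t,h,x)$ on $\T^3$, with $h,x\in[-\frac12,\frac12]$, and call $h$ the \emph{height}. We fix the following smooth functions.
\begin{itemize}
\item $\phi:[-\frac12,\frac12]\to[-1,1]$ is odd, $\phi'>0$ on $(0,\frac12)$, $\phi(\frac1{40})<\frac1{40}$ and $\phi(\frac12)=1$. All its derivatives vanish at $0$ and $\frac12$.
\item $\chi:\T\to\T$ is odd, $\chi'>0$ on $\mathcal V=(\frac15,\frac12)\cup(\frac12,\frac45)$, and $\chi$ vanishes with all its derivatives outside $\mathcal V$.
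\item $b:\T\to[0,\infty)$ is even, is supported in $|t|<\frac1{20}$, and has integral $1$.
\item $\beta:\T^2\to[0,\frac1{100}]$ equals $\frac1{100}$ outside the two discs of radius $\frac1{40}$ centered at $(\pm\frac18,0)$. On both discs it is the same strictly increasing function of the distance to the center, where it vanishes.
\item $\zeta(t,x)=\zeta_1(t)\zeta_2(x)$, with $\zeta_1,\zeta_2$ even and valued in $[0,1]$. It equals $1$ for $\frac1{10}\leq|t|\leq\frac3{20}$, $|x|\leq\frac18$. It is supported in $\frac1{20}<|t|<\frac15$, $|x|<\frac38$, and $|\zeta_2'|\leq8$.
\item $\Gamma:[0,\infty)\to[0,1]$ is non-decreasing, with $\Gamma(s)=s$ for $s\leq\frac14$ and $\Gamma(s)=1$ for $s\geq\frac12$.
\end{itemize}

A \emph{profile} is a smooth non-decreasing function $K:\R\to[0,\infty)$, constant on $[1,\infty)$, such that $0.99<K(\frac1{100})\leq K(1)<1.01$ and $\{K=0\}=(-\infty,u(K)]$ for some $u(K)\geq0$. A \emph{parameter} is a pair $\pa=(K,\alpha)$, where $K$ is a profile and $\alpha\in(0,1)$. Parameters carry the topology of $C^\infty\times\R$.

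Given $\pa$, we define $Y:\T^3\to\T$ by
\[
Y(t,h,x)=(1-\zeta)x+\zeta\int_{\beta-x}^{\beta+x}K(v)\,dv .
\]
Where $\partial_x\zeta\neq0$, the integral differs from $x$ by less than $0.02$. It follows that $Y_x>\frac12$ outside $\Omega=\{\beta+|x|<\frac1{100}\}$, while on $\Omega$ we have $Y_x=K(\beta+x)+K(\beta-x)$. Hence $Y$ is monotone in $x$, and
\[
Z=\{Y_x=0\}=\{\beta+|x|\leq u(K)\}\subset\{Y=0\}.
\]
The set $Z$ has positive volume if $u(K)>0$, and consists of two points otherwise. We set
\[
\kappa=\Gamma(Y_x),\qquad \varrho=Y_x/\Gamma(Y_x).
\]
The function $\varrho$ is smooth, takes values in $[\frac14,4]$, and equals $1$ on $Z$. Let $\mu$ be the probability measure with density proportional to $\varrho$.

On $\T\times[-\frac12,\frac12]\times\T$ consider the smooth vector field
\begin{equation}\label{field}
X=\frac{\phi(h)}{\varrho}\,(Y_x\partial_t-Y_t\partial_x)+\alpha|\phi(h)|\,b(t)\,\partial_x .
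\end{equation}
It vanishes on $Z$. It preserves $\mu$, because $\varrho=1$ on the support of $b$. Outside $Z$ we can use $(t,h,Y)$ as coordinates, and then
\[
X=\phi(h)\kappa\,\partial_t+\alpha|\phi(h)|b(t)\,\partial_Y,\qquad \varrho\,dt\,dh\,dx=\kappa^{-1}dt\,dh\,dY.
\]
Let $H$ be the time-one map of $X$. For $|h|\geq\frac1{40}$ we have $\kappa=1$, so that
\begin{equation}\label{explicit}
H(t,h,Y)=\Big(t+\phi(h),\ h,\ Y+\alpha\Big|\int_t^{t+\phi(h)}b\,\Big|\Big).
\end{equation}
At $h=\pm\frac12$ this agrees to infinite order with $(t,h,Y+\alpha)$. Therefore $H$ is a smooth diffeomorphism of $\T^3$. Finally, we put
\[
V(t,h,x)=(t,h+\chi(t),x),\qquad f=f_\pa=H\circ V .
\]
Since $Y=x$ for $|t|\geq\frac15$, the map $V$ preserves $Y$ and $\mu$. So $f$ is a $C^\infty$ diffeomorphism preserving $\mu$, and both $f$ and $\mu$ depend continuously on $\pa$. The map $f$ commutes with the involution $J(t,h,x)=(-t,-h,x)$.

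\begin{lemma}\label{speed}
On a level set $\{Y=y\}$ with $y\neq0$, regard $\kappa$ and $x$ as functions of $(t,h)$. Then $\phi\,\partial_h\kappa\geq0$. The $C^2$ norm of $\kappa$ and the Lipschitz constant of $x$ are bounded in terms of $\|K\|_{C^2}$ only.
\end{lemma}

\begin{proof}
Outside $\Omega$ we have $Y_x>\frac12$ and $\kappa$ is locally equal to $1$, so we work in $\Omega$. Set $v_\pm=\beta\pm x$ and $k=K(v_+)+K(v_-)$, so that $\kappa=\Gamma(k)$. On the level set these are functions of $\beta$. Differentiating $\int_{v_-}^{v_+}K=y$ and $v_++v_-=2\beta$ gives
\[
\dot v_\pm=2K(v_\mp)/k\in[0,2].
\]
Thus $|\dot x|\leq1$, and $\dot k=K'(v_+)\dot v_++K'(v_-)\dot v_-$ is bounded and non-negative. As $h\,\partial_h\beta\geq0$, the sign condition follows. One more differentiation gives
\[
|\ddot k|\lesssim\|K''\|_\infty+\big(K'(v_+)+K'(v_-)\big)^2/k .
\]
This is bounded, since a non-negative function on $\R$ satisfies $(K')^2\leq2\|K''\|_\infty K$.
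\end{proof}

\subsection{Leaves and Cells}

Let $\Sigma$ be $\T^2$ without the two segments $\{|t|\leq\frac1{20},\ h\in\{0,\frac12\}\}$. From now on $\mathcal B$ contains the circles $t=0$, $h=0$ and $h=\frac12$. The form $\sgn(h)b(t)\,dt$ is smooth and closed on $\Sigma$, and its group of periods is $\Z$. Let $L$ be the associated infinite cyclic cover. On $L$ the form has a primitive $\Psi$, which we take integer valued where $|t|\geq\frac1{20}$.

The set $\{t=0\}$ cuts $L$ into \emph{cells} $C_j$, $j\in\Z$. On $C_j$ we have $\Psi=j+\psi$, where $\psi(t,h)=\sgn(h)\int_{1/2}^tb$ for $0<t<1$. One passes from $C_j$ to $C_{j+1}$ by crossing $\{t=0\}$ to the right at positive height, or to the left at negative height.

We call $\mathbf y=Y-\alpha\psi$ the \emph{label} of a point of $\T^3$. For $y\in\T\setminus\alpha\Z$, the equation $Y(t,h,x)=y+\alpha\Psi$ defines a map $\iota_y:L\to\T^3\setminus Z$. It is Lipschitz by Lemma \ref{speed}, and it sends $C_j$ to the points of label $y+j\alpha$. By construction,
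\[
f\circ\iota_y=\iota_y\circ F_y,
\]
where $F_y:L\to L$ is the vertical twist in each cell, followed by the time-one map of $\phi(h)\kappa\,\partial_t$. The map $F_y$ preserves $m_y=\kappa^{-1}dt\,dh$, and it increases the index of the cell by $0$ or $1$. By Lemma \ref{speed}, the bound $B$ on the derivatives of $F_y^{\pm1}$ is uniform in $y$ and locally uniform in $\pa$. Up to a constant factor,
\begin{equation}\label{disintegration}
\mu|_{\T^3\setminus Z}=\int_\T(\iota_y)_*(m_y|_{C_0})\,dy .
\end{equation}

Orbits enter $C_0$ through the open set
\[
S=C_0\cap F_y(C_{-1})=C_0\cap\big(\{0<t<\phi(h)\}\cup\{1+\phi(h)<t<1\}\big).
\]
It does not depend on $y$ or $\pa$, and $\kappa=1$ on it. We denote its area by $|S|$, and the normalized area on it by $\nu$.

\subsection{Hyperbolicity along the Leaves}

The derivatives $DF_y$, written in the coordinates $(t,h)$, define a matrix cocycle $A^n(\x)$ over $f$ on $\T^3\setminus Z$. Let $\hat A^n$ be the same cocycle written in the frame $(\kappa\partial_t,\partial_h)$. The variational equation gives
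\begin{equation}\label{shears}
\hat A=\begin{pmatrix}1&s\\0&1\end{pmatrix}\begin{pmatrix}1&0\\ \chi'(t)&1\end{pmatrix},
\end{equation}
where $s$ is the integral of $\phi'+\phi\,\partial_h\kappa/\kappa$ along the trajectory of $X$. By Lemma \ref{speed}, $s\geq\phi'(h+\chi(t))\geq0$. In particular, $A$ preserves the cone $\mathcal C_+=\{v_1v_2\geq0\}$, and $A^{-1}$ preserves $\mathcal C_-=\{v_1v_2\leq0\}$.

Let $\mathcal O_y\subset L$ be the open set where some $DF_y^n$, $n\geq1$, has four positive entries.

\begin{lemma}\label{positive}
The sets $\mathcal O_y$ and $\mathcal O_y\cap S$ are connected, and have full measure in $L$ and $S$ respectively.
\end{lemma}

\begin{proof}
By \eqref{shears}, a point is in $\mathcal O_y$ if its orbit has $t\in\mathcal V$ at some time $n\geq0$, and $h\notin\{0,\frac12\}$ at some time $n\geq1$.

Take a point with $h\notin\{0,\frac12\}$. The second condition holds at time $1$ or $2$. The orbit keeps its height until it reaches $\mathcal V$. If $|\phi(h)|<\frac14$, it moves around the circle in steps shorter than $\frac14$, so it does reach $\mathcal V$. Otherwise it follows the rotation by $\phi(h)\notin\Z$. It can then miss $\mathcal V$ only if it has period $2$ or $3$ and passes through $t=\frac12$. This excludes finitely many points of $\Sigma$.

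Thus $\mathcal O_y$ contains the two strips $\{0<\pm h<\frac12\}$ of $L$, up to a discrete set. It also contains the points with $h\in\{0,\frac12\}$ and $\chi(t)\notin\{0,\frac12\}$. These join the two strips, and those with $h=\frac12$ join the two halves of $S$.
\end{proof}

\begin{lemma}\label{growth}
For almost every $\x\notin Z$ we have $\frac1n\log\det A^n(\x)\to0$, and all four entries of $A^n(\x)$ grow exponentially.
\end{lemma}

\begin{proof}
The function $\log\det A=\log\kappa\circ f-\log\kappa$ is bounded. Its Birkhoff averages converge, and by recurrence the limit is $0$. So $\kappa$ is subexponential along orbits, and it is enough to consider $\hat A^n$. By Lemma \ref{positive}, almost every point belongs, for some $m$, to the set where $\hat A^m\geq M_m=\left(\begin{smallmatrix}1&1/m\\1/m&1\end{smallmatrix}\right)$ entrywise. Almost every point of this set returns to it with positive frequency. Since $\hat A$ is everywhere at least the identity matrix, we get $\hat A^n(\x)\geq M_m^{\lfloor cn\rfloor}$ for some $c>0$ and all large $n$.
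\end{proof}

We say that a point $\iota_y(w)$ belongs to a block if $w$ belongs to that block for $F_y$. Objects attached to a parameter $\pa_n$ will carry the subscript $n$.

\begin{lemma}\label{blocks}
Suppose that $\pa_n\to\pa$ and $u(K_n)\to u(K)$. Given $\mathcal B$ and $\delta>0$, there are $\lambda,C$ such that, for all large $n$, the block $\Lambda(\lambda,C)$ of $f_n$ covers $\T^3\setminus Z_n$ up to $\mu_n$-measure $\delta$.
\end{lemma}

\begin{proof}
Set $\sigma=10^{-5}$. Choose $\lambda>0$ such that the growth rate in Lemma \ref{growth} exceeds $2\lambda$ outside a set of measure $\sigma\delta/20$. Let $\gamma>0$ be small in terms of $\lambda$ and $B$. Call a point \emph{strong} if the entries of $A^N$ exceed $e^{2\lambda N}$. Call it \emph{tame} if they exceed $1$ and $|\log\det A^N|<\gamma N$.

For a large $N$, the non-strong and the non-tame points of $\T^3\setminus Z$ have measure less than $\sigma\delta/10$ and $\gamma\delta/10$ respectively. The same holds for $\pa_n$ when $n$ is large, because $A_n^N\to A^N$ almost everywhere outside $Z$ and $\mu_n(Z\setminus Z_n)\to0$. We fix such an $n$ and drop it from the notation.

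By the maximal ergodic theorem for $f^{\pm N}$, the following holds for $\x$ outside a set of measure $\delta/2$. For every $m$, among the points $f^{iN}\x$ with $|i|\leq m$, at most $2\sigma(m+1)$ are not strong and at most $2\gamma(m+1)$ are not tame.

Below, $c$ depends only on $B$, and $C_1$ depends only on $B,N,\lambda$. At a tame point $A^N$ does not decrease the $\ell^1$ norm on $\mathcal C_+$, and at a strong point it multiplies it by at least $e^{2\lambda N}$. So for $v\in\mathcal C_+$, $j\in\Z$ and $l\geq0$,
\begin{gather*}
\|A^l(f^j\x)v\|\geq C_1^{-1}e^{2\lambda l-(4\sigma\lambda+c\gamma)(|j|+l)}\|v\|,\\
|\log\det A^l(f^j\x)|\leq C_1+c\gamma(|j|+l).
\end{gather*}
By nested intersection of cones, choose invariant lines $E^u\subset\mathcal C_+$ and $E^s\subset\mathcal C_-$ along the orbit. At the $N$-th image of a tame point, $E^u$ makes an angle at least $C_1^{-1}$ with $\mathcal C_-$. Such a point occurs within $C_1+c\gamma|j|$ steps of time $j$, and one step changes angles by a bounded factor. After increasing $c$ and $C_1$, the angle between $E^s$ and $E^u$ at time $j$ is therefore at least $C_1^{-1}e^{-c\gamma|j|}$.

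The first inequality above controls $E^u$. To control $E^s$ we use
\[
\|A^l|_{E^s}\|\,\|A^l|_{E^u}\|\sin\angle_{j+l}=\det A^l\,\sin\angle_j ,
\]
where $\angle_j$ is the angle at time $j$. For $\gamma$ small and $C$ large, this gives the first three conditions in the definition of a block. The last one fails on a set of measure $O(\sum_j1/e_j)$, which is less than $\delta/2$ for $C$ large.
\end{proof}

Taking a constant sequence, we see that for almost every $y$ almost every point of $L$ is regular.

\section{Proof of the Kolmogorov Property}\label{kolmogorov}

\subsection{Saturation}

We first show that typical leaves are essentially accessible. The argument for the length of the invariant curves is that of Katok and Burns \cite{K94}.

\begin{lemma}\label{hopf}
The following holds for almost every $y$. Let $g$ be a measurable function on $L$, or on $S$. Suppose that, outside a null set, $g(w)=g(w')$ whenever $w'\in W^s(w)\cup W^u(w)$. Then $g$ is almost everywhere constant.
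\end{lemma}

\begin{proof}
By \eqref{shears}, $DF_y$ does not decrease the size of the second component of a vector in $\mathcal C_+$. So vectors interior to $\mathcal C_+$ are not contracted, and stable curves are tangent to $\mathcal C_-$. In the same way, unstable curves are tangent to $\mathcal C_+$.

Set $Q(v)=|v_1v_2|/\kappa$. Let $\ell(w)\in[0,\infty]$ be the integral of $\sqrt Q$ over the half of $W^s(w)$ that leaves $w$ downwards and to the right. If $DF_y^nv\in\mathcal C_-$, then \eqref{shears} gives $Q(DF^n_yv)\leq Q(v)$. The inequality is strict when $v\neq0$ and $DF_y^n$ has positive entries. Hence $\ell\circ F_y\leq\ell$, and at a point of $\mathcal O_y$ where $\ell$ is finite, $\ell$ eventually decreases strictly. On the other hand, $\ell$ defines a function on $\T^3\setminus Z$ that is monotone along orbits, and so is almost everywhere invariant. Therefore $\ell=\infty$ almost everywhere.

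The same applies to the other half, and to unstable curves. A monotone curve contained in a compact square has finite $\ell$. So both halves of $W^s(w)$ and of $W^u(w)$ leave any such square, for almost every $w$. We add the remaining points to the null set $N$ of the statement.

Fix $w_0\in\mathcal O_y$ in the domain of $g$. In a small square around $w_0$ some $DF_y^n$ is positive, so the slopes of stable curves lie in a compact subset of $(-\infty,0)$. It follows that, for $a,a'\notin N$ close enough to $w_0$, the decreasing curve $W^s(a)$ crosses the increasing curve $W^u(a')$ transversally inside the square.

By absolute continuity, for almost all such $a,a'$ the set $N$ has zero length in $W^u(a)$ and in $W^u(a')$. For the same reason, some stable curve then joins a point of $W^u(a)\setminus N$ near $a$ to a point of $W^u(a')\setminus N$ in the square. This gives $g(a)=g(a')$. So $g$ is essentially constant near $w_0$, and Lemma \ref{positive} concludes the proof.
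\end{proof}

\begin{theorem}\label{criterion}
If $u(K)=0$ and $\alpha$ is irrational, then $(f,\mu)$ is Kolmogorov.
\end{theorem}

\begin{proof}
Let $g$ be Pinsker-measurable. Since $\iota_y$ is Lipschitz, Theorem \ref{pinsker} and \eqref{disintegration} show that Lemma \ref{hopf} applies to $g\circ\iota_y$ for almost every $y$. So $g\circ\iota_y$ is almost everywhere equal to a constant $\bar g(y)$. The maps $\iota_y$ and $\iota_{y+\alpha}$ differ by a deck transformation, hence $\bar g(y+\alpha)=\bar g(y)$ and $\bar g$ is constant. As $Z$ is null, $g$ is constant.
\end{proof}

\subsection{The Passage through a Cell}

We record two further consequences of Lemma \ref{hopf}, which do not require $u(K)=0$.

\begin{lemma}\label{passage}
For almost every $y$, almost every orbit of $F_y$ visits all the cells.
\end{lemma}

\begin{proof}
Let $N^+$ and $N^-$ be the sets of points whose forward, respectively backward, orbit meets finitely many cells. The points whose forward orbit stays in $C_j$ form a set of finite measure that is mapped into itself, so this set is invariant up to a null set. The same holds for backward orbits. Hence both $N^+$ and $N^-$ agree almost everywhere with the set of points that never change cell. This set is disjoint from $S$. Since $N^+$ is saturated by stable curves and $N^-$ by unstable curves, it is null by Lemma \ref{hopf}.
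\end{proof}

For $\xi\in S$, let $\tau(\xi,y)\geq1$ be the time at which its $F_y$-orbit enters $C_1$. Let $G_y(\xi)\in S$ be the entry point, brought back by the deck transformation. Neither depends on $\alpha$, and $G_y$ is invertible and preserves $\nu$. We set
\[
G(\xi,y)=(G_y\xi,\,y+\alpha),\qquad G^j(\xi,y)=(G_y^j\xi,\,y+j\alpha),
\]
and we denote by $h_j=h_j(\xi,y)$ the height of $G_y^j\xi$. The space $S\times\T$ always carries the measure $d\nu\,dy$. Outside $Z$, the map $f$ is the tower over $G$ with height function $\tau$. That is, for $g\geq0$,
\begin{equation}\label{tower}
\int_{\T^3\setminus Z}g\,\varrho\,d\x=|S|\int_{S\times\T}\ \sum_{0\leq l<\tau(\xi,y)}g(f^l\iota_y\xi)\,d\nu\,dy .
\end{equation}

If $\pa_n\to\pa$, then $\tau_n\to\tau$ and $G_n\to G$ almost everywhere, because a typical orbit has $y\neq0$ and never lands on $\{t=0\}$. All these maps preserve the same measure. Consequently,
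\begin{equation}\label{weak}
g\circ G_n^j\to g\circ G^j\ \text{ in }L^1,\qquad\text{for every }g\in L^1(S\times\T)\text{ and }j\geq0 .
\end{equation}

\begin{lemma}\label{mixing}
If $\alpha=p/q$, then $G_y^q$ is mixing on $(S,\nu)$ for almost every $y$.
\end{lemma}

\begin{proof}
A regular orbit approaches $\{t=0\}$ more slowly than its stable curve contracts. So two typical points of $S$ on the same stable curve are eventually in the same cell at all times, and they are forward asymptotic under $G_y^q$. The same holds for unstable curves in backward time. By Theorem \ref{coudene} and Lemma \ref{hopf}, for $g_0\in L^2(\nu)$ all weak accumulation points of $g_0\circ G_y^{qn}$ are constant.
\end{proof}

\section{Uniform Decorrelation}\label{decorrelation}

In this section we show that the heights at two distant cells are nearly uncorrelated. The estimate must be uniform in the distance and in the parameter, so mixing alone is not enough. We combine it with the local product structure.

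Let $\Pi_\rho$ be the conditional expectation on $(S,\nu)$ with respect to the square grid of mesh $\rho$.

\begin{lemma}\label{product}
Given $B,\lambda,C$ and $\delta>0$, there is $\rho>0$ with the following property. Let $\Lambda=\Lambda(\lambda,C)$ be the block of a map $F_y$ with bound $B$. Let $g^s,g^u:S\to[-1,1]$ be measurable, and constant on $W^s_r(a)\cap S$ and $W^u_r(a)\cap S$ respectively, for every $a\in\Lambda\cap S$. Then
\[
\Big|\int g^sg^u\,d\nu\Big|\leq\|\Pi_\rho g^s\|_{L^1(\nu)}+2\nu(S\setminus\Lambda)+\delta .
\]
\end{lemma}

\begin{proof}
Let $s\to0$. All error terms below depend only on $s,B,\lambda,C$. Up to measure $o(1)$, cover $S$ by disjoint squares of side $s$, at distance at least $s$ from its boundary. Discard those that miss $\Lambda$. In each remaining square pick $w\in\Lambda$. Tile the square, up to a fraction $o(1)$, by parallelograms $R$ with sides of length $s^2$ parallel to $E^s(w)$ and $E^u(w)$.

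Let $R^*$ be the set of the local intersections $W^s_r(a)\cap W^u_r(a')$, for $a,a'\in\Lambda\cap R$. By Theorem \ref{pesin}(2), we have $\Lambda\cap R\subset R^*$ and $|R^*\setminus R|=o(|R|)$. The two families of curves identify $R^*$ with a product of two sets.

Area on $R^*$ is a product measure up to a factor $1+o(1)$. To see this, slice a subset of $R^*$ by lines parallel to $E^s(w)$, and move the slices to one such line by the unstable holonomy. Up to the factor $(1+o(1))\sin\angle(E^s(w),E^u(w))$, its area becomes the integral over this line of its lengths in the unstable curves. The stable holonomy identifies length on these curves up to a factor $1+o(1)$.

On $R^*$ the functions $g^s$ and $g^u$ depend on different coordinates. Thus $|\int_{R^*}g^sg^u|\leq|\int_{R^*}g^s|+o(|R|)$, and therefore
\[
\Big|\int_Rg^sg^u\Big|\leq\Big|\int_Rg^s\Big|+2|R\setminus\Lambda|+o(|R|).
\]
For $\rho=s^3$ we have $|\int_Rg^s|\leq\int_R|\Pi_\rho g^s|+o(|R|)$. It remains to sum over the parallelograms and the discarded squares.
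\end{proof}

\begin{theorem}\label{independence}
Suppose that $\pa_n\to\pa=(K,p/q)$ and $u(K_n)\to u(K)$. Let $\theta:\T\to[-1,1]$ be a step function with $\int\theta(h)\,d\nu=0$, and let $\delta>0$. There is $N$ such that, for all large $n$ and all $y$ outside a set of measure $\delta$, the heights defined by $\pa_n$ satisfy
\[
\Big|\int\theta(h_i)\theta(h_j)\,d\nu\Big|\leq\delta\qquad\text{for all }i\leq0\text{ and }j\geq N .
\]
\end{theorem}

\begin{proof}
Fix an integer $M$ with $\sqrt{2/M}<\delta/3$. Add to $\mathcal B$ the horizontal circles where $\theta$ jumps. By our choice of $r$, the function $\theta(h_j)$ is then constant on the local stable arcs of a block for $j\geq0$, and on its local unstable arcs for $j\leq0$.

Let $\Lambda_{n,y}$ denote the block of $F_y$ for the parameter $\pa_n$. By Lemma \ref{blocks} and Markov's inequality, we can choose $\lambda,C$ such that, for large $n$,
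\begin{equation}\label{goodleaf}
\nu(S\setminus\Lambda_{n,y})\leq\delta/6
\end{equation}
for $y$ outside a set of measure $\delta/2M$. Let $\rho$ be given by Lemma \ref{product} with error $\delta/3$. Let $\mathcal E\subset L^2(\nu)$ be the finite-dimensional space of functions of mean zero that are constant on the squares of the grid.

By Lemma \ref{mixing}, there is a multiple $N_1$ of $q$ with the following property for the parameter $\pa$. For $y$ outside a set of measure $\delta/4$, unit vectors from two different spaces
\[
\mathcal E_l=\mathcal E\circ G_y^{lN_1},\qquad0\leq l<M,
\]
have inner product at most $1/2M$ in absolute value. By \eqref{weak}, for large $n$ the same holds for $\pa_n$ with the bound $1/M$, outside a set of measure $\delta/2$. Take such a $y$ for which, moreover, \eqref{goodleaf} holds at all the points $y+lN_1\alpha_n$. In total we have excluded measure at most $\delta$.

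Set $N=MN_1$, and let $i\leq0$ and $j\geq N$. The sum of the orthogonal projections onto the spaces $\mathcal E_l$ has norm at most $2$. So for some $l$ the projection of $\theta(h_j)$ onto $\mathcal E_l$ has norm at most $\sqrt{2/M}$. Change variables by $G_y^{lN_1}$, and apply Lemma \ref{product} at the label $y+lN_1\alpha_n$, with $g^s=\theta(h_{j-lN_1})$ and $g^u=\theta(h_{i-lN_1})$. Since $g^s$ has mean zero, $\|\Pi_\rho g^s\|_{L^1}\leq\sqrt{2/M}$. Each of the three terms in that lemma is thus at most $\delta/3$.
\end{proof}

\section{Perturbations Producing Desynchronization}\label{perturbations}

Throughout this section $\pa=(K,p/q)$, with $p/q$ in lowest terms and $u=u(K)>0$. The function
\[
z_\pa=q\,\mathbf y:\T^3\to\T
\]
is $f$-invariant. Let $\bar\tau(z)$ be the conditional expectation of $\tau$ given $qy=z$, and let $\tau_*=\int_\T\bar\tau$, which is finite by \eqref{tower}. The distribution function
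\[
\mathcal N(z)=\frac1{\tau_*}\int_0^z\bar\tau,\qquad z\in\R,
\]
induces a homeomorphism of $\T$. By \eqref{tower}, the \emph{phase} $\vartheta=\mathcal N\circ z_\pa$ is uniformly distributed for $\mu$ conditioned on $\T^3\setminus Z$.

\subsection{The Clock}

Fix a smooth non-decreasing function $K_*$ that vanishes on $(-\infty,0]$, is strictly increasing on $[0,1]$, is constant on $[2,\infty)$, and has $\int_0^1K_*=\frac12$. For $z\in\T\setminus\{0\}$ put
\[
\omega(z)=1/K_*(s),\qquad\text{where }\int_0^sK_*=|z| .
\]
This is a continuous, strictly decreasing function of $|z|$.

Given $0<\va<u$ and positive integers $\tilde p,\tilde q$ with $\tilde pq-p\tilde q=1$, we define
\begin{equation}\label{perturbation}
\tilde K(v)=K(v)+\frac1{\va\tilde q}\,K_*\Big(\frac{v-u+\va}{\va}\Big),\qquad\tilde\pa=(\tilde K,\tilde p/\tilde q).
\end{equation}
Then $u(\tilde K)=u-\va$. For fixed $\va$ we can let $\tilde q\to\infty$, and then $\tilde\pa\to\pa$. Under $\tilde G$, the quantity $qy$ advances by $1/\tilde q$ at each step.

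\begin{theorem}\label{clock}
There are $c>0$, numbers $\va_n\to0$, and parameters $\pa_n=(K_n,p_n/q_n)\to\pa$ of the form \eqref{perturbation} with $\va=\va_n$ and $q_n\to\infty$, such that the following holds. Set
\[
v_n(\x)=\frac1{q_n\big(\tau_*+\va_nc\,\omega(z_{\pa_n}(\x))\big)} .
\]
Then, for every $R>0$,
\[
\max_{0\leq l\leq Rq_n/\va_n}\big|\vartheta(f_n^l\x)-\vartheta(\x)-l\,v_n(\x)\big|\longrightarrow0\qquad\text{in measure on }\T^3\setminus Z .
\]
\end{theorem}

\begin{proof}
Consider the $\tilde G$-orbit of $(\xi,y)$. Call an index $j$ \emph{critical} if $|y+j\tilde p/\tilde q|<1/2\tilde q$. For almost every $y$, the critical indices form one residue class modulo $\tilde q$. Define
\[
T(s)=\frac1{\tilde q}\sum_{0\leq j<s\tilde q}\tilde\tau\circ\tilde G^j=T^\circ(s)+T^\bullet(s),
\]
where $T^\bullet$ collects the critical indices and $T^\circ$ the others.

\medskip
\emph{Step 1: ordinary cells.} Fix $\va$ and let $\tilde q\to\infty$. We claim that
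\begin{equation}\label{ordinary}
T^\circ(s)-\tau_*\big(\mathcal N(qy+s)-\mathcal N(qy)\big)\longrightarrow0
\end{equation}
in measure, uniformly for $s$ in bounded intervals.

The functions $\tau^\circ=\tilde\tau\,1_{\{|y|\geq1/2\tilde q\}}$ converge almost everywhere to $\tau$. In the interior of $Z$ we have $|\tilde{\mathbf y}|=|\tilde Y|<1/2\tilde q$, because $\int_0^1K_*=\frac12$. So \eqref{tower} gives
\[
|S|\int\tau^\circ\leq\int_{\T^3\setminus Z}\tilde\varrho\longrightarrow|S|\int\tau .
\]
By Scheff\'e's lemma, $\tau^\circ\to\tau$ in $L^1$. We may therefore replace $\tau^\circ$ by $\tau$ in the sum defining $T^\circ(s)$.

By Lemma \ref{mixing}, the $G$-invariant functions are the functions of $qy$. Hence the Birkhoff average of $\tau-\bar\tau(qy)$ under $G$, over a suitable fixed number of steps, is as small in $L^1$ as we wish. By \eqref{weak}, it remains small under $\tilde G$. Cutting the sum into pieces of this length, we may replace $\tau$ by $\bar\tau(qy)$.

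What is left is the Riemann sum $\tilde q^{-1}\sum_{j<s\tilde q}\bar\tau(qy+j/\tilde q)$. It converges in $L^1(dy)$ to $\int_{qy}^{qy+s}\bar\tau$, as one sees by approximating $\bar\tau$ with continuous functions. This proves \eqref{ordinary} for each $s$. Uniformity follows because both terms are monotone in $s$ and $\mathcal N$ is uniformly continuous.

\medskip
\emph{Step 2: one critical cell.} Let $\Delta_\va=\{\beta<u-\va\}$, a union of two discs. Over $\Delta_\va$, for $|x|\leq\frac18$, we have $|\tilde Y|=\int_0^{\beta+|x|}\tilde K$. In a critical cell this equals $|\tilde z|/\tilde q$, where $\tilde z=\tilde qy\in\T$. Thus $\beta+|x|<u$ there, and for large $\tilde q$,
\[
\tilde\kappa=\tilde K(\beta+|x|)=\frac1{\va\tilde q\,\omega(\tilde z)}\qquad\text{on }\Delta_\va .
\]
An orbit in the region $|t|\leq\frac15$, $0<|h|<\frac1{40}$ keeps its height and crosses the region monotonically. So in the cell $C_j$ it can meet $\Delta_\va$ in two passages only: on its way in, at height $h_j$, and on its way out, at height $h_{j+1}$.

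Let $\theta_\va(h)$ be the length of the chord of one disc of $\Delta_\va$ at height $h$, divided by $|\phi(h)|$. For critical $j$ we obtain
\begin{equation}\label{critical}
\tilde\tau\circ\tilde G^j=\va\tilde q\,\omega(\tilde z)\big(\theta_\va(h_j)+\theta_\va(h_{j+1})\big)+\tau^{\rm out}\circ\tilde G^j+O(1).
\end{equation}
Here $\tau^{\rm out}(\xi,y)$ is the time spent in the cell outside $\Delta_\va$ if $|y|<1/2\tilde q$, and is zero otherwise.

By \eqref{tower}, $|S|\int\tau^{\rm out}$ is at most the integral of $\tilde\varrho$ over $\{|\tilde{\mathbf y}|<1/2\tilde q,\ \beta\geq u-\va\}$. Now $\tilde{\mathbf y}\to\mathbf y$ uniformly, and $\mathbf y\neq0$ almost everywhere outside $Z$. Therefore
\begin{equation}\label{out}
\limsup_{\tilde q\to\infty}\,|S|\int\tau^{\rm out}\leq{\rm vol}\big(Z\cap\{\beta\geq u-\va\}\big)\leq2\va\,{\rm area}\{u-\va\leq\beta\leq u\}=o(\va).
\end{equation}
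Under $\nu$ the height has density $|\phi|/|S|$. So, as $\va\to0$, the functions $\theta_\va(h)$ increase and converge in $L^1(\nu)$ to $\theta_0(h)$. We set
\[
c=2\int\theta_0(h)\,d\nu={\rm area}\{\beta<u\}/|S|>0 .
\]

We now take any sequence $\va_n\to0$, and choose $\tilde q=q_n$ so large that:
\begin{itemize}
\item $\pa_n\to\pa$ and $\va_nq_n\to\infty$;
\item $\int\tau_n^{\rm out}=o(\va_n)$, which is possible by \eqref{out};
\item the difference in \eqref{ordinary} is at most $1/n$ in absolute value for all $s\leq n/\va_n$, outside a set of measure $1/n$.
\end{itemize}

\emph{Step 3: many critical cells.} Let $j_1<j_2<\dots$ be the non-negative critical indices for $\pa_n$. We claim that, whenever $\theta(h)\in L^1(\nu)$ and $m_n\to\infty$,
\begin{equation}\label{lln}
\frac1{m_n}\sum_{i=1}^{m_n}\theta(h_{j_i})\longrightarrow\int\theta(h)\,d\nu\qquad\text{in }L^1(S\times\T),
\end{equation}
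and that the same holds with $j_i+1$ in place of $j_i$.

For fixed $y$ all the $h_j$ have the same law. So we may assume that $\theta$ is a step function of mean zero, with $|\theta|\leq1$. Given $\delta$, take $N$ from Theorem \ref{independence}, which applies because $u(K_n)\to u$. Consider a $y$ that satisfies its conclusion and has no critical index in $[-1,N]$. This excludes measure at most $\delta+(N+2)/q_n$.

For any two critical indices $j<j'$, there is a multiple $k$ of $q_n$ with $j+1\leq k$ and $k+N\leq j'$. After $k$ steps the label is again $y$. So the theorem bounds by $\delta$ the correlations of the pairs $(j,j')$ and $(j+1,j'+1)$. The square of the $L^2(\nu)$ norm of either average is then at most $1/m_n+\delta$, and \eqref{lln} follows.

Now sum \eqref{critical} over the critical indices below $\sigma q_n/\va_n$, whose number is $\sigma/\va_n+O(1)$. The contribution of the last two terms to $T^\bullet(\sigma/\va_n)$ tends to $0$ in $L^1$, by the choice of $q_n$. The law of $\omega(q_ny)$ does not depend on $n$. So \eqref{lln} gives
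\[
T^\bullet(\sigma/\va_n)-c\,\sigma\,\omega(q_ny)\longrightarrow0\qquad\text{in measure.}
\]
By monotonicity, this is uniform for $\sigma$ in bounded intervals.

\medskip
\emph{Step 4: conclusion.} Put $E(s)=\mathcal N(qy+s)-\mathcal N(qy)$, and note that $|E(s)-s|\leq1$. By Steps 1 and 3, outside a subset of $S\times\T$ of measure $o(1)$,
\begin{equation}\label{total}
T(s)=\big(\tau_*+\va_nc\,\omega(q_ny)\big)E(s)+o(1)\qquad\text{for all }0\leq s\leq\frac{2R}{\tau_*\va_n}.
\end{equation}
Write $\x=f_n^{l_0}\iota_y\xi$, with $0\leq l_0<\tau_n(\xi,y)$. Since $u(K_n)\to u$, formula \eqref{tower} and Scheff\'e's lemma give $\tau_n\to\tau$ in $L^1$. Hence \eqref{total} holds, and $l_0=o(q_n)$, for $\x$ outside a set of measure $o(1)$.

At time $l\leq Rq_n/\va_n$ the orbit is in the cell of index $sq_n$, where
\[
T(s)\leq(l+l_0)/q_n<T(s+1/q_n).
\]
By \eqref{total}, $E(s)=l\,v_n(\x)+o(1)$. In this cell $q\,\mathbf y_n=qy+s$. As $q\,\mathbf y_n\to z_\pa$ uniformly, we conclude that $\vartheta(f_n^l\x)-\vartheta(\x)=E(s)+o(1)$ in $\T$.
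\end{proof}

\subsection{An Inequality for Joinings}

For $\delta>0$, fix a continuous function $g_\delta:\T^2\to[0,1]$ that equals $1$ where $\big||z|-|z'|\big|\leq\delta$ and vanishes where $\big||z|-|z'|\big|\geq2\delta$. Its integral is at most $8\delta$. We measure how well two points are synchronized by
\[
D_{\pa,\delta}(\x,\x')=g_\delta\big(z_\pa(\x),z_\pa(\x')\big).
\]
We denote by $\mathcal J(\pa)$ the set of joinings of $(f_\pa,\mu_\pa)$ with itself.

\begin{theorem}\label{step}
Let $\pa_n$ be as in Theorem \ref{clock}, and let $\delta,\delta'>0$. For all large $n$,
\begin{equation}\label{small}
\int D_{\pa_n,\delta'}\,d(\mu_n\times\mu_n)<9\delta'+2\mu(Z),
\end{equation}
and every $\PP\in\mathcal J(\pa_n)$ satisfies
\begin{equation}\label{joining}
\int D_{\pa,\delta}\,d\PP\leq\int D_{\pa_n,\delta'}\,d\PP+\int D_{\pa,\delta}\,d(\mu\times\mu)+4\mu(Z)+\delta' .
\end{equation}
\end{theorem}

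\begin{proof}
Outside $Z_n$, the label has density proportional to $\int\tau_n(\cdot,y)\,d\nu$, and these densities converge in $L^1$. Since $q_n\to\infty$, the law of $z_{\pa_n}=q_n\mathbf y_n$ conditioned on this set tends to Lebesgue measure. As $Z_n\subset Z$, we obtain \eqref{small}.

Write $D_{\pa,\delta}(\x,\x')=g(\vartheta(\x),\vartheta(\x'))$, with $g$ continuous on $\T^2$. Since $\vartheta$ is uniformly distributed outside $Z$,
\[
\int_{\T^2}g\leq\int D_{\pa,\delta}\,d(\mu\times\mu)+2\mu(Z).
\]
Approximate $g$ within $\delta'/8$ by a trigonometric polynomial.

Consider points $\x,\x'$ at which $|z_{\pa_n}|\geq\delta'/20$, and such that $D_{\pa_n,\delta'}(\x,\x')<1$. The two corresponding values of $\omega$ are bounded, and their difference is bounded away from zero. So there is $c_1>0$ such that, for large $n$, every non-zero frequency $(k,k')$ of the polynomial satisfies
\[
c_1\va_n/q_n\leq|k\,v_n(\x)+k'v_n(\x')|\leq\tfrac12 .
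\]
Indeed, this quantity has order $\va_n/q_n$ if $k+k'=0$, and order $1/q_n$ otherwise. Along the translation by $(v_n(\x),v_n(\x'))$, the average of the corresponding character over $l_n=\lfloor Rq_n/\va_n\rfloor$ steps is thus $O(1/c_1R)$.

We fix $R$ large and apply Theorem \ref{clock}. For large $n$ we obtain a set $E_n\subset\T^3$, with $\mu_n(E_n)\leq\mu(Z)+\delta'/4$, such that
\[
\frac1{l_n}\sum_{0\leq l<l_n}D_{\pa,\delta}(f_n^l\x,f_n^l\x')\leq\int_{\T^2}g+\frac{\delta'}2
\]
whenever $\x,\x'\notin E_n$ and $D_{\pa_n,\delta'}(\x,\x')<1$. The remaining pairs have $\PP$-measure at most $2\mu_n(E_n)+\int D_{\pa_n,\delta'}\,d\PP$, and on them the average is at most $1$. Integrating against the invariant measure $\PP$ gives \eqref{joining}.
\end{proof}

\section{The Iterative Scheme}\label{scheme}

Inequalities such as \eqref{joining} survive later perturbations, thanks to the following stability lemma.

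\begin{lemma}\label{stability}
Let $\pa_n\to\pa$. Let $D_n\to D$ uniformly, where these are bounded measurable functions on $\T^3\times\T^3$. Suppose that $D$ is continuous at every pair of points outside the tori $t=0$, $h=0$, $h=\frac12$. Then
\[
\limsup_{n\to\infty}\ \sup_{\PP\in\mathcal J(\pa_n)}\int D_n\,d\PP\leq\sup_{\PP\in\mathcal J(\pa)}\int D\,d\PP .
\]
\end{lemma}

\begin{proof}
Any weak limit of measures $\PP_n\in\mathcal J(\pa_n)$ belongs to $\mathcal J(\pa)$. Its marginals are smooth, so it gives no mass to the discontinuities of $D$.
\end{proof}

\subsection{The Induction}

Set $\delta_k=2^{-k}10^{-3}$. We construct parameters $\pa_k=(K_k,p_k/q_k)$, with $K_0\leq K_1\leq\dots$, such that the functions $D_k=D_{\pa_k,\delta_k}$ satisfy:
\begin{enumerate}
\item $0<\mu_k(Z_k)<\delta_k$;
\item $\int D_k\,d(\mu_k\times\mu_k)<13\delta_k$;
\item $\sup_{\PP\in\mathcal J(\pa_k)}\int(D_0-D_k)\,d\PP<40(\delta_0+\dots+\delta_k)$.
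\end{enumerate}

To start, take a profile $K_0$ that satisfies condition 1. The law of the label outside $Z_0$ is absolutely continuous and does not depend on $\alpha$. So, as in the proof of \eqref{small}, condition 2 holds for $\alpha=1/q_0$ with $q_0$ large. Condition 3 is trivial for $k=0$.

Divide $\T$ into arcs of length at most $\delta_0$, none of which has $0$ as an endpoint. Let $\mathcal Q$ be the partition of $\T^3$ into their preimages under $z_{\pa_0}$. Its atoms are $J$-invariant and have boundaries of volume zero. Moreover, $D_0=1$ on pairs of points in the same atom.

Let $\mathbf X_\pa$ be the process generated by $\mathcal Q$ under $(f_\pa,\mu_\pa)$. It depends continuously on $\pa$ in the weak topology, so its entropy is upper semicontinuous. Along with $\pa_k$ we choose a closed ball $\mathcal U_k\subset\operatorname{int}\mathcal U_{k-1}$ around it, of radius at most $2^{-k}$ for a complete metric on $C^\infty\times\R$. We take it so small that:
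\begin{enumerate}
\setcounter{enumi}{3}
\item $\Ent(\mathbf X_\pa)\leq\Ent(\mathbf X_{\pa_k})+\delta_k$ for every parameter $\pa\in\mathcal U_k$;
\item on $\mathcal U_k$ we have $K(1)<1.01$ and $\alpha\in(0,1)$, and $\alpha$ avoids the first $k$ terms of a fixed enumeration of $\mathbb Q$.
\end{enumerate}

Suppose that $\pa_k$ and $\mathcal U_k$ have been chosen. Apply Theorem \ref{step} to $\pa_k$, with $\delta=\delta_k$ and $\delta'=\delta_{k+1}$. Let $\tilde\pa=(\tilde K,\tilde p/\tilde q)$ be a late term of the resulting sequence, and put $\tilde D=D_{\tilde\pa,\delta_{k+1}}$. We may assume that $\tilde\pa$ is interior to $\mathcal U_k$, and that $\tilde p/\tilde q$ avoids the first $k+1$ rationals.

By \eqref{small}, the pair $\tilde\pa,\tilde D$ satisfies condition 2 for $k+1$. By Lemma \ref{stability}, condition 3 for $k$ remains true with $\mathcal J(\tilde\pa)$ in place of $\mathcal J(\pa_k)$. By \eqref{joining},
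\[
\int(D_k-\tilde D)\,d\PP\leq13\delta_k+4\delta_k+\delta_{k+1}=35\delta_{k+1}\qquad\text{for all }\PP\in\mathcal J(\tilde\pa).
\]
Adding these two bounds, we see that $\tilde\pa,\tilde D$ satisfy condition 3 for $k+1$.

It remains to shrink the set $Z$. We set
\[
K_{k+1}(v)=\tilde K(v)+\eta\,K_*\big(4(v-u')\big),\qquad\pa_{k+1}=(K_{k+1},\tilde p/\tilde q),
\]
where $0<u'<u(\tilde K)$ and $\eta>0$. Then $u(K_{k+1})=u'$, and we fix $u'$ so small that condition 1 holds. As $\eta\to0$, we have $\pa_{k+1}\to\tilde\pa$, and $D_{k+1}\to\tilde D$ uniformly. By Lemma \ref{stability}, conditions 2 and 3 persist for small $\eta$. We then choose $\mathcal U_{k+1}$, which completes the induction.

\subsection{Conclusion of the Proof}

\begin{proof}[Proof of Theorem \ref{main}]
The sequence $\pa_k$ converges to a pair $\pa=(K,\alpha)$ that lies in every $\mathcal U_k$. The profiles increase and $u(K_k)\to0$, so $K$ is a profile with $u(K)=0$. By condition 5, $\alpha$ is irrational. Theorem \ref{criterion} shows that $(f_\pa,\mu_\pa)$ is Kolmogorov.

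We claim that $\mathbf X=\mathbf X_\pa$ is not finitely determined. Suppose that it is, and put $\mathbf X_k=\mathbf X_{\pa_k}$. These processes converge weakly to $\mathbf X$, which is ergodic and hence an extreme point of the set of stationary processes. So their ergodic decompositions converge to the point mass at $\mathbf X$.

By upper semicontinuity, all but a proportion $o(1)$ of the ergodic components of $\mathbf X_k$ have entropy at most $\Ent(\mathbf X)+o(1)$. These entropies are bounded, and by condition 4 their average is at least $\Ent(\mathbf X)-\delta_k$. Hence most components are close to $\mathbf X$ both weakly and in entropy. They are then $\bar d$-close to $\mathbf X$, and by convexity $\bar d(\mathbf X_k,\mathbf X)\to0$.

Fix $k$ with $\bar d(\mathbf X_k,\mathbf X)<0.1$. Lift an optimal joining to a joining of $(f_k,\mu_k)$ with $\mathbf X$. Let $\mu_k^{\mathbf s}$ be its conditional measures on $\T^3$, given the sample path $\mathbf s$ of $\mathbf X$. Define
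\[
\PP=\int\mu_k^{\mathbf s}\times\mu_k^{\mathbf s}\,d\mathbf X(\mathbf s)\in\mathcal J(\pa_k).
\]
With $\PP$-probability at least $0.8$, both points lie in the atom of $\mathcal Q$ named by $\mathbf s$ at time $0$. Thus $\int D_0\,d\PP\geq0.8$.

On the other hand, $z_{\pa_k}$ is $f_k$-invariant. So its law under $\mu_k^{\mathbf s}$ is a shift-invariant function of $\mathbf s$, and by ergodicity it is constant. The two copies of $z_{\pa_k}$ are therefore independent under $\PP$. Conditions 2 and 3 now give
\[
\int D_0\,d\PP<13\delta_k+80\delta_0<0.1,
\]
a contradiction.

By Theorem \ref{ornstein}, $(f_\pa,\mu_\pa)$ is not Bernoulli. The density of $\mu_\pa$ is smooth and positive, so by Moser's theorem \cite{Mos} the map $f_\pa$ is smoothly conjugate to one that preserves Lebesgue measure.
\end{proof}

\section{Other Manifolds}\label{manifolds}

We transplant the example by the method of Katok \cite{K79} and of Brin, Feldman and Katok \cite{BFK}.

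\begin{proof}[Proof of Theorem \ref{all}]
Let $M$ have dimension $d\geq3$, and let $\pa=(K,\alpha)$ be the parameter constructed above. Choose $\alpha_2,\dots,\alpha_{d-2}\in(0,1)$ such that the translation by $\boldsymbol\alpha=(\alpha,\alpha_2,\dots,\alpha_{d-2})$ is minimal on $\T^{d-2}$. Introduce new coordinates $x_2,\dots,x_{d-2}$, and add $|\phi(h)|b(t)\sum_{i\geq2}\alpha_i\partial_{x_i}$ to the vector field \eqref{field}.

This defines a smooth extension $\hat f$ of $f_\pa$ to $\T^2\times\T^{d-2}$. Its leaves are given by $\iota_y$ together with the equations $x_i=y_i+\alpha_i\Psi$, and it acts on them by the same maps $F_y$. The proof of Theorem \ref{criterion}, with $\boldsymbol\alpha$ in place of $\alpha$, shows that $\hat f$ is Kolmogorov.

The quotient of $\T^2$ by $(t,h)\mapsto(-t,-h)$ is a sphere with four cone points. Around each of them we use the area preserving chart $w\mapsto w^2/(\sqrt2\,|w|)$, where $w$ is a local complex coordinate on $\T^2$. Over these four points, $\hat f$ agrees to infinite order with a translation of the factor $\T^{d-2}$. The derivatives of the chart and of its inverse grow only polynomially at the origin. So $\hat f$ descends to a smooth diffeomorphism $\bar f$ of $S^2\times\T^{d-2}$.

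The map $\bar f$ is Kolmogorov, being a factor of $\hat f$. Since $\mathcal Q$ is $J$-invariant, $\mathbf X_\pa$ is a factor of $\bar f$. By Theorem \ref{ornstein}, $\bar f$ is not Bernoulli.

Remove the fiber over $(0,0)$, and call $U\cong\R^2\times\T^{d-2}$ what remains. The complement of a cut locus in $M$ is an open set of full measure diffeomorphic to $\R^d$. By polar coordinates, $\R^k$ without a subspace of codimension two is diffeomorphic to $\R^{k-1}\times\T$. Applying this repeatedly, we get a diffeomorphism $\Theta$ from $U$ onto an open subset of $M$ of full measure. Two volume forms of the same finite mass on a connected oriented manifold without boundary are diffeomorphic \cite{GS}. So we may assume that $\Theta$ sends normalized Lebesgue measure to the normalized volume of $M$. Note that $\Theta$ does not depend on $\phi$ or on $\pa$.

For large $k$, let $U_k\subset U$ be the compact set where $\frac1{k+1}\leq|(t,h)|\leq\frac1k$. Let $r_k$ be the minimum of $1/k$ and $\dist(\Theta U_k,M\setminus\Theta U)$. There are $\eta_k>0$, depending only on $\Theta$, with the following property. If $\bar f$ is $\eta_k$-close to the identity in $C^k(U_k)$, then $\Theta\bar f\Theta^{-1}$ is $r_k^k$-close to the identity in $C^k(\Theta U_k)$. When this holds for all large $k$, the extension of $\Theta\bar f\Theta^{-1}$ by the identity is a $C^\infty$ diffeomorphism of $M$.

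Near the fiber over $(0,0)$, the map $\hat f$ is given by \eqref{explicit}, with $Y=x$ and with $\boldsymbol\alpha$ in place of $\alpha$. Its distance from the identity in $C^k(U_k)$ thus tends to zero with the $C^k$ norm of $\phi$ on $[-\frac1k,\frac1k]$, uniformly in $K$ and $\boldsymbol\alpha$. So it suffices to choose $\phi$ flat enough at $0$ before running the construction.

The resulting diffeomorphism of $M$ is measurably isomorphic to $\bar f$. Its invariant measure has a smooth positive density, because $\varrho=1$ near the four singular fibers. A last application of Moser's theorem makes it volume preserving.
\end{proof}

\end{document}
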